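# The Communication Cost of Truthfulness in Flexible Public Projects

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the flexible combinatorial public project problem, at most $k$ out of $m$ items are chosen to serve agents with submodular valuations. The greedy algorithm approximates the optimal welfare within a constant factor. Truthful mechanisms that use only value queries cannot do so. It has remained open whether richer queries, together with randomization, remove this gap.

The first part of this paper studies coalitions of agents that make identical declarations, and shows that such a coalition behaves much like a single agent. The second part uses this to answer the question in the negative. Every truthful-in-expectation mechanism that communicates at most $2^{m^{1/8}}$ bits has approximation ratio $m^{\Omega(1/(\log\log m)^2)}$. In particular, no constant or polylogarithmic ratio is attainable with polynomially many queries of any kind.

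## 1 Introduction

Algorithmic mechanism design asks how much is lost when an efficient algorithm must also give its participants a reason to report their true preferences. The VCG method provides this incentive, but it requires exact optimization. Nisan and Ronen (2007) showed that, in combinatorial auctions, VCG payments make an algorithm truthful essentially only when it optimizes exactly over its own range. Their proof rests on two ideas. Each agent's utility is identified with one common objective. The declarations are then changed one agent at a time, in such a way that the objective never deteriorates. We apply these ideas to a different problem, and to mechanisms with arbitrary payments.

The *combinatorial public project problem* was introduced by Papadimitriou, Schapira and Singer (2008). There are $m$ items and $n$ agents with monotone submodular valuations. One set of items is chosen for all the agents, and the goal is to maximize the total welfare. In the *exact* version the set must have size $k$. In the *flexible* version it may have any size up to $k$. Without incentives the two versions are equivalent, and the greedy algorithm has ratio $e/(e-1)$ (Nemhauser, Wolsey & Fisher, 1978).

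With incentives they differ, because a mechanism can use the freedom to choose fewer items. For coverage valuations, the flexible version has a polynomial time truthful-in-expectation mechanism with ratio $e/(e-1)$ (Dughmi, 2011). The exact version has none with a constant ratio unless $NP\subseteq P/poly$ (Dobzinski & Vondrák, 2012). For general submodular valuations, the best known efficient truthful mechanisms have ratio $O(\min\{n,\sqrt m\})$ (see Section 2.3).

Dobzinski (2011) asked whether the flexible version admits a good, efficient, truthful-in-expectation mechanism. Dughmi and Vondrák (2011) ruled out mechanisms that use only value queries. The question remained open for demand queries and for general communication. The distinction matters: in combinatorial auctions with submodular bidders, it separates polynomial from polylogarithmic ratios (Dobzinski, 2011).

### 1.1 Coalitions Behave Like Single Agents

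A single agent's utility cannot fall when its valuation is raised pointwise. The first part of this paper proves a counterpart for a group of agents that all declare the same valuation. After averaging over the scale of the declaration, the value obtained by the group cannot fall noticeably when its common valuation is raised. This allows us to hide a group's favorite set among exponentially many others without weakening the group.

### 1.2 Efficient Truthful Mechanisms Approximate Poorly

The second part proves the following.

**Theorem:** Any truthful-in-expectation mechanism for flexible public projects with $n\ge m$ submodular agents either communicates more than $2^{m^{1/8}}$ bits or has approximation ratio $m^{\Omega(1/(\log\log m)^2)}$.

Loosely speaking, a good mechanism must let an agent with very high values pull the outcome toward any set $A$ of $k$ items. We show that if a coalition can pull the outcome toward any set of a given size, then a larger coalition can pull it *more strongly* toward any set that is a constant factor larger. To see this, we hide $A$ among many subsets of a larger set $B$. A second coalition then raises its values in small steps, supporting $A$ at each step. With little communication the mechanism cannot tell whether this support is present, so it can be withdrawn. Repeating the amplification eventually yields more value than any outcome has.

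Several earlier approaches should be compared with ours. Papadimitriou et al. (2008) proved a communication bound for ratio $m^{1/2-\epsilon}$, for deterministic mechanisms and the exact version. The bounds of Dobzinski (2011) and of Dughmi and Vondrák (2011) show that one agent's best choice is hard to find by value queries. Under general communication that agent can simply announce its choice. Communication separations for auctions (Assadi et al., 2020; Ron et al., 2024) concern deterministic mechanisms and constant factors. We know of no earlier communication bound that separates truthful mechanisms from algorithms for flexible public projects.

We borrow two further ideas. Amplifying a small gain along a chain of nested sets is due to Dughmi and Vondrák (2011). Hiding exponentially many sets in a submodular function, in order to reduce from set disjointness, appears in the work of Dobzinski and Vondrák (2013).

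## 2 Preliminaries

This section presents the model and the one external theorem that we use.

### 2.1 Problems and Mechanisms

**Definition 1 (flexible public project problem)** An *outcome* is a set $S\subseteq[m]$ with $|S|\le k$. Each agent $i$ privately knows a monotone submodular *valuation* $v^i$ with $v^i(\emptyset)=0$. The *welfare* of $S$ is $\sum_i v^i(S)$.

**Definition 2 (truthful mechanism)** A *mechanism* maps declared valuations to a random outcome and to payments. It is *truthful* (in expectation) if, for all declarations of the others, each agent maximizes its expected value minus its expected payment by declaring its valuation. It has *ratio* $\alpha$ if its expected welfare is always at least $1/\alpha$ of the optimum.

Deterministic and universally truthful mechanisms are special cases. We assume neither individual rationality nor any restriction on the payments.

**Notation:** A *type* is a set function $f$ such that $f-f(\emptyset)$ is a valuation. Declaring $f$ means declaring this valuation; the constant has no effect on incentives. Nonnegative combinations of types are types. A function is *bounded by $c$* if its values on outcomes lie in $[0,c]$. Given a profile of declarations, $E[f]$ denotes the expectation of $f$ at the resulting outcome.

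### 2.2 Communication Considerations

A mechanism is run by a public-coin protocol in which the agents write on a shared board. The outcome is determined by the board and the coins. The *communication* is the maximum number of bits written. We do not charge for computing the payments.

**Theorem 2.1 (Razborov, 1992)** *Alice and Bob each hold a $b$-element subset of $[4b-1]$, and their sets share either zero elements or one. Any public-coin protocol that distinguishes these cases with error at most $1/3$ uses $\Omega(b)$ bits.*

### 2.3 Example: Two Truthful Mechanisms

A *random dictatorship* lets a uniformly chosen agent select the outcome. It is truthful and has ratio $n$.

Alternatively, partition the items into $\lceil m/k\rceil$ outcomes and run VCG over these outcomes and the singletons. This is truthful and has ratio $\min\{k,\lceil m/k\rceil\}=O(\sqrt m)$ (cf. Schapira & Singer, 2008).

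## 3 Coalitions in Truthful Mechanisms

This section proves two properties of every truthful mechanism. Neither involves communication.

### 3.1 Changing the Declarations One at a Time

The first property is the hybrid argument, applied to the standard weak monotonicity inequality.

**Lemma 3.1 (hybrid)** *Suppose that all the members of a coalition change their declarations from $f$ to $f'$, while the other declarations stay fixed. Then $E[f'-f]$ does not decrease. In particular, if $f$ is bounded by $c$ and $f'=a\varphi$ with $a>0$, then $E[\varphi]$ decreases by at most $c/a$.*

**Proof:** Let the members switch one at a time. For each switch, add the truthfulness inequalities of the types $f$ and $f'$. The payments cancel, and we obtain that $E[f'-f]$ does not decrease. For the second statement, the change in $aE[\varphi]$ is at least the change in $E[f]$, which is at least $-c$. ∎

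### 3.2 Raising a Common Valuation

**Lemma 3.2 (enlargement)** *Let $R\ge2$ be an integer and $M=R^5$. Fix a coalition of $c$ agents and the declarations of all the others. For a type $e$, let $V(e)$ be the average over $\tau\in\{0,\dots,M-1\}$ of $E[e]$ when all the members declare $\tau e$. If $e_1\le e_2$ are types bounded by $1$, then*
$$V(e_2)\ge V(e_1)-12c^2/R .$$

For one agent, $MV(e)$ approximates the gain in utility from type $0$ to type $Me$. A coalition has no common utility function. We show that after smoothing, its vector of values is nevertheless close to a gradient.

**Proof:** Let member $i$ declare $w^i_1e_1+w^i_2e_2$, where $w^i\in\mathbb Z_{\ge0}^2$. Write $x_r(w)=E[e_r]\in[0,1]$, and let $\Delta^i_r$ denote the forward difference in the coordinate $w^i_r$.

Put $Q=R^3$. Let $X_r(w)$ be the average of $x_r(w+\xi)$ over $\xi\in\{0,\dots,Q-1\}^{2c}$. A first difference of $X_r$ has absolute value at most $1/Q$. A second difference in two distinct coordinates has absolute value at most $2/Q^2$.

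**Claim 3.3** $|\Delta^i_2X_1-\Delta^i_1X_2|\le 2/Q^2$.

**Proof:** Let $U$ be the expected utility of member $i$ when its type equals its declaration. By truthfulness, $d_r=\Delta^i_rU-x_r$ satisfies $0\le d_r\le\Delta^i_rx_r$. Hence the average of $d_r$ over $Q$ consecutive values of $w^i_r$ lies in $[0,1/Q]$.

Let $\bar d_r$ denote $d_r$ averaged over $\xi$. Then $\Delta^i_2\bar d_1$ is $1/Q$ times the difference of two numbers in $[0,1/Q]$, and so is $\Delta^i_1\bar d_2$. The claim follows from $\Delta^i_2\Delta^i_1U=\Delta^i_1\Delta^i_2U$. ∎

For $(a,a')\in\mathbb Z_{\ge0}^2$, let $Y_r(a,a')$ be the value of $X_r$ when every $w^i$ equals $(a,a')$. Move the members one at a time and use the bound on second differences. This shows that $Y_1(a,a'+1)-Y_1(a,a')$ is within $c^2/Q^2$ of $\sum_i\Delta^i_2X_1$. The symmetric statement holds for $Y_2$. By Claim 3.3,
$$Y_1(a,a')+Y_2(a+1,a')-Y_1(a,a'+1)-Y_2(a,a')\le 4c^2/Q^2 .$$
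Sum over all $(a,a')$ with $a+a'<M$. The interior terms cancel, leaving
$$\sum_{a<M}Y_1(a,0)-\sum_{a<M}Y_2(0,a)+\sum_{a<M}\big[Y_2(M-a,a)-Y_1(M-a-1,a+1)\big]\le \frac{4c^2M^2}{Q^2}.$$
Each bracket is at least $-2c/Q$, by $Y_2\ge Y_1$ and the bound on first differences. Therefore
$$\frac1M\sum_{a<M}Y_2(0,a)\ \ge\ \frac1M\sum_{a<M}Y_1(a,0)-\frac{2c}{Q}-\frac{4c^2}{R}.\tag{1}$$

It remains to remove the noise. Put $H=R^4$. When one member switches from $(a-H)e_1$ to $(a+\xi_1)e_1+\xi_2e_2$, Lemma 3.1 shows that $x_1$ falls by at most $Q/H=1/R$. So for $a\ge H$, the value $Y_1(a,0)$ is at least $E[e_1]-c/R$, evaluated at the common declaration $(a-H)e_1$. Shifting the range of $\tau$ by $H$ changes an average by at most $H/M=1/R$. Thus the average on the right of (1) is at least $V(e_1)-(c+1)/R$.

Similarly, when one member switches from $\xi_1e_1+(a+\xi_2)e_2$ to $(a+H)e_2$, the value $x_2$ falls by at most $Q/(H-Q)\le2/R$. Thus the left side of (1) is at most $V(e_2)+(2c+1)/R$. The errors add up to at most $12c^2/R$. ∎

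## 4 Limitations of Truthful Mechanisms for Flexible Public Projects

This section proves our main result. Section 4.1 describes the valuations that we use. Section 4.2 carries out the amplification.

**Theorem 4.1** *There is a constant $c_0>0$ such that the following holds for all sufficiently large $m$, for $k=\lceil\sqrt m\rceil$, and for all $n$. A truthful mechanism for the flexible public project problem with communication at most $2^{m^{1/8}}$ has ratio*
$$\alpha\ \ge\ \tfrac16\min\{n,m\}^{c_0/(\log\log m)^2}.$$

**Notation:** Throughout, $m$ is sufficiently large, and
$$K=\lceil\log_2m\rceil,\quad T=K^2,\quad \kappa=\frac1{8K},\quad \delta=\frac\kappa4,\quad \varepsilon=m^{-2},\quad s=\lceil m^{1/4}\rceil,\quad q=2^{90}.$$
For a set $B$ of items, let $h_B(S)$ be $\sqrt{|S\cap B|+s}\,/\,(4\sqrt k)$, rounded down to a multiple of $m^{-3}$. This function is a type (see the Appendix), and it is bounded by $1/2$.

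### 4.1 Hiding Many Sets in a Valuation

We need two kinds of bonus for outcomes that concentrate on a hidden subset of $B$. The bonuses $y_j$ add up over the hidden sets, and can only be used with a small weight. The bonus $g_G$ resembles their maximum, and can be used with a much larger weight.

**Lemma 4.2 (hidden sets)** *There is a rational $\omega=\Theta(1/\log\log m)$, with $\omega\le1/4$, for which the following holds. Let $B$ be a set of items whose size is divisible by $q$, and let $N\le2^s$. There are sets $A_1,\dots,A_N\subseteq B$ of size $|B|/q$, and nonnegative functions $y_j$ for $j\in[N]$ and $g_G$ for $G\subseteq[N]$. Writing $h=h_B$ and $y_F=\sum_{j\in F}y_j$, they satisfy, for all $F,G,D\subseteq[N]$:*

1. *$h+\kappa\omega y_F+\omega' g_G$ is a type whenever $0\le\omega'\le\omega$.*
2. *$y_F\le Kh$ and $g_G\le h$.*
3. *$g_\emptyset=0$ and $0\le g_{G\cup D}-g_G\le y_D$.*
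4. *$h+\omega g_{\{j\}}\ge(1+\omega)h_{A_j}-m^{-1/8}$ for every $j$.*

The proof is in the Appendix. By property 2, the types in property 1 are bounded by $1$.

### 4.2 Amplifying the Power of a Coalition

Fix a mechanism as in Theorem 4.1. We may assume that $\alpha\le m^{1/10}$. Let $L$ be the largest integer with $(2T)^L\le\min\{n,m\}^{1/20}$, and note that $kq^L\le m$. We use $T^L$ agents, and all the others declare $0$ throughout. Put
$$p_\ell=\frac{(1+\omega/2)^\ell}{5\alpha},\qquad \rho_\ell=m^{24(2T)^\ell}.$$
The declarations of the agents outside a coalition are called its *background*.

**Proposition 4.3** *Let $0\le\ell\le L$ and $a>0$. Let $C$ be a coalition of $T^\ell$ agents, and let $B$ be a set of $kq^\ell$ items. If the members of $C$ declare $ah_B$ and each type in the background is bounded by $a/\rho_\ell$, then $E[h_B]\ge p_\ell$.*

The proposition implies Theorem 4.1. Indeed, $p_L\le1$ gives $\alpha\ge(1+\omega/2)^L/5$, while $L>\log\min\{n,m\}/(20\log 2T)-1$ and $\omega=\Theta(1/\log\log m)$.

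**Proof of Proposition 4.3:** We use induction on $\ell$.

For $\ell=0$, let the single member first declare the additive valuation $\varepsilon a|S\cap B|/k$. The optimal welfare is at least $\varepsilon a$, and the background contributes at most $ma/\rho_0\le\varepsilon^2a$. Hence $E[|S\cap B|/k]\ge1/\alpha-\varepsilon$. On outcomes we have $h_B(S)\ge|S\cap B|/(4k)-m^{-3}$. Switching to $ah_B$ loses at most $\varepsilon$, by Lemma 3.1. Thus $E[h_B]\ge1/(4\alpha)-2\varepsilon\ge p_0$.

Now assume the proposition for some $\ell<L$, and fix $B$ of size $kq^{\ell+1}$. Write $\rho=\rho_\ell$, and put
$$b=m^5\big\lceil2^{m^{1/8}}\big\rceil,\qquad J=\lceil m^{1/10}\rceil,\qquad N_i=2^im^3b^J .$$
Apply Lemma 4.2 to $B$ with $N=N_T$, which is at most $2^s$. We call the elements of $[N]$ *labels*.

We assign the labels to the hidden sets by a uniformly random permutation. From now on, $E$ also averages over this permutation. Lemmas 3.1 and 3.2 hold for each permutation, and so they hold on average. Moreover, an expectation is unchanged if we rename the labels simultaneously in the declarations and in the function being measured.

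For a set $\Omega$ of labels, a background is *$\Omega$-symmetric* if renaming labels within $\Omega$ does not change it. A background that does not involve the labels is symmetric. Define
$$W_\Omega=h+\kappa\omega y_\Omega,\qquad P=(1+\omega)p_\ell-m^{-1/8},\qquad \theta=\frac{\kappa-\delta}{1-\delta},\qquad \mu_i=(m^{22}\rho)^i .$$
Let $\beta_0=0$ and $\beta_{i+1}=\theta P+(1-\theta)\beta_i-1/m$.

By property 4, a coalition of $T^\ell$ agents can obtain the value $P$ for a type with the large bonus $\omega g$. The next lemma shows that $T$ such coalitions together obtain almost as much for $W_\Omega$, whose bonus is much smaller.

**Lemma 4.4** *Let $0\le i\le T$ and $a>0$, and let $\Omega$ be a set of $N_i$ labels. Suppose that $iT^\ell$ agents declare $aW_\Omega$, and that the background is $\Omega$-symmetric and bounded by $a/\mu_i$. Then $E[W_\Omega]\ge\beta_i$.*

**Proof:** The case $i=0$ is trivial. Assume the lemma for $i$, and consider an instance of it for $i+1$.

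Split the coalition into $C_1$, of size $T^\ell$, and $C_2$, of size $iT^\ell$. The argument is unaffected by multiplying all declarations by a common factor. We therefore choose units so that $a=m^{20}\mu_i$. The background, which stays fixed throughout, is then bounded by $t_0=\varepsilon/\rho$.

Fix $F\subset\Omega$ of size $N_i$. All other sets of labels below lie in $\Omega\setminus F$. Put $M=m^{15}$ and
$$W=W_F,\qquad \Phi_G=W+\omega g_G .$$
The function $\Phi_G$ is our common objective. The members of $C_1$ will declare multiples of it. The members of $C_2$ will change their declarations essentially only in its direction. They use the two types
$$u(t,G)=t\,(W+\delta\omega g_G),\qquad u^*(t,Y)=t\,\big((1+\delta)W+2\delta\omega g_Y\big).$$

We first show that labels valued only by $C_2$ attract little weight.

**Claim 4.5** *Let $D$ be disjoint from $G$ and $G_0$, with $|D|\le b^J$. If $C_1$ declares $\tau\Phi_G$ and $C_2$ declares $u^*(t,G_0\cup D)$, then $E[y_D]\le\varepsilon$.*

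**Proof:** Consider the profile in which $W$ is replaced by $W_{F\cup D}$ in both declarations, and $g_{G_0\cup D}$ is replaced by $g_{G_0}$. This profile is symmetric in the labels of $F\cup D$. By property 2, it has $E[y_D]\le K|D|/|F|\le K/m^3$.

Restore the declarations of $C_1$. This subtracts a nonnegative multiple of $y_D$ from them, so $E[y_D]$ does not increase, by Lemma 3.1.

Now restore the declarations of $C_2$. This subtracts
$$\varphi=\gamma y_D-2\delta\omega t\,(g_{G_0\cup D}-g_{G_0}),\qquad\text{where }\gamma=(1+\delta)\kappa\omega t .$$
By Lemma 3.1, $E[\varphi]$ does not increase. Property 3 and $2\delta=\kappa/2$ give $\gamma y_D/2\le\varphi\le\gamma y_D$. Hence $E[y_D]$ at most doubles, and $2K/m^3\le\varepsilon$. ∎

Let $\Psi(t,G)$ be the average over $\tau\in\{0,\dots,M-1\}$ of $E[\Phi_G]$ when $C_1$ declares $\tau\Phi_G$ and $C_2$ declares $u(t,G)$. By symmetry, it depends on $G$ only through $|G|$. Put $\lambda=(1+\delta)/(1-\delta)$.

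**Claim 4.6** *If $|G|=b^r$ with $r<J$, and $|G'|=b^{r+1}$, then $\Psi(\lambda t,G')\ge\Psi(t,G)-4\varepsilon$.*

**Proof:** Choose $4b-1$ disjoint *blocks* of $b^r$ labels each in $\Omega\setminus F$, one of which is $G$. Let $G'$, $Y$ and $Y'$ be unions of $b$ blocks each, with $G'\cap Y=G$ and $G'\cap Y'=\emptyset$. We make four moves, and each loses at most $\varepsilon$ in the averaged objective.

*Move 1: $C_2$ supports $G$, together with some decoys.* It switches from $u(t,G)$ to $u^*(t,Y)$. The difference is
$$\delta t\,\big(\Phi_G+2\omega(g_Y-g_G)\big).$$
By Lemma 3.1 and property 3, $E[\Phi_G]$ falls by at most $2\omega E[y_{Y\setminus G}]$, evaluated after the move. By Claim 4.5 with $G_0=G$, this is at most $\varepsilon$.

*Move 2: $C_1$ hides $G$.* It switches from $\tau\Phi_G$ to $\tau\Phi_{G'}$, and the objective becomes $\Phi_{G'}\ge\Phi_G$. Lemma 3.2 with $R=m^3$ bounds the loss by $12|C_1|^2/m^3\le\varepsilon$.

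*Move 3: the support is withdrawn.* $C_2$ switches from $u^*(t,Y)$ to $u^*(t,Y')$. Suppose that this changes the average of $E[\Phi_{G'}]$ by more than $\varepsilon$. We solve the problem of Theorem 2.1 as follows.

Alice and Bob read their inputs as sets of $b$ blocks, with unions $\tilde Y$ and $\tilde G$ respectively. They draw $\tau$ and the assignment of labels using public coins. They then run the mechanism. Alice simulates $C_2$ with type $u^*(t,\tilde Y)$. Bob simulates the background, and simulates $C_1$ with type $\tau\Phi_{\tilde G}$. Finally, Bob evaluates $\Phi_{\tilde G}$ at the outcome.

By symmetry, the expectation of this number depends only on whether the inputs intersect. The two possible expectations are those before and after Move 3. Thus $O(\varepsilon^{-2})$ independent runs distinguish the cases. They use $O(m^42^{m^{1/8}})=o(b)$ bits, contradicting Theorem 2.1.

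*Move 4: the decoys are removed.* $C_2$ switches from $u^*(t,Y')$ to $u(\lambda t,G')$. Since $\lambda-(1+\delta)=\lambda\delta$, the difference is
$$\delta t\,\big(\lambda\Phi_{G'}-2\omega g_{Y'}\big).$$
By Lemma 3.1 and property 3, $E[\Phi_{G'}]$ falls by at most $2\omega E[y_{Y'}]$, evaluated before the move. By Claim 4.5 with $G_0=\emptyset$, this is at most $\varepsilon$. ∎

We now let $C_2$ rise from negligible values to dominant ones.

Start with a single label $j$ and with $C_2$ declaring $u(t_0,\{j\})$. Let $C_1$ declare $\varepsilon h_{A_j}$. All the other declarations are bounded by $\varepsilon/\rho$. Hence Proposition 4.3 for $\ell$ applies, for every assignment of the labels, and gives $E[h_{A_j}]\ge p_\ell$. By property 4, $E[\Phi_{\{j\}}]\ge P$. For $\tau\ge1$, switching $C_1$ to $\tau\Phi_{\{j\}}$ loses at most $\varepsilon$. The term $\tau=0$ has weight $1/M$. Therefore $\Psi(t_0,\{j\})\ge P-2\varepsilon$.

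Apply Claim 4.6 repeatedly, until $t$ first reaches $\mu_iM/\varepsilon$. At that point $t\le2\mu_iM/\varepsilon$, and so $t/t_0\le\mu_{i+1}\le\rho_L$. Since $\lambda\ge e^\delta$, the number of steps is at most $\delta^{-1}\ln\rho_L=O(m^{1/20}\log^2m)$, which is less than $J$. Let $t$ and $G$ be the final values, and let $\Pi_\tau$ be the profile in which $C_1$ declares $\tau\Phi_G$ and $C_2$ declares $u(t,G)$. On average over $\tau$, these profiles satisfy
$$E[W+\omega g_G]\ge P-(4J+2)\varepsilon.\tag{2}$$

Next, fix $\tau$, and let $C_2$ declare $\varepsilon tW$ instead. Its background, which includes $C_1$, is $F$-symmetric and is bounded by $M\le\varepsilon t/\mu_i$. The present lemma for $i$ gives $E[W]\ge\beta_i$. Switching $C_2$ back to $u(t,G)$ and using Lemma 3.1, we find that every $\Pi_\tau$ satisfies
$$E[W+\delta\omega g_G]\ge\beta_i-\varepsilon.\tag{3}$$
(For $i=0$, this inequality is trivial.)

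We have $\theta+(1-\theta)\delta=\kappa$. Property 3 gives $g_G\le y_G$, so $W_\Omega\ge W+\kappa\omega g_G$. Combining (2) and (3) with weights $\theta$ and $1-\theta$, we obtain a $\tau$ for which $\Pi_\tau$ satisfies
$$E[W_\Omega]\ge\theta P+(1-\theta)\beta_i-(4J+2)\varepsilon .$$
Finally, switch $C_1$ and then $C_2$ to $aW_\Omega$. Their current types are bounded by $M$ and $t$, and both bounds are at most $\varepsilon a$. Each switch therefore loses at most $\varepsilon$. Since $(4J+4)\varepsilon\le1/m$, this completes the proof of Lemma 4.4. ∎

We return to Proposition 4.3, for $\ell+1$. Since $\theta\ge\kappa/2$ and $T=K^2$, we have $(1-\theta)^T\le e^{-K/16}\le\omega/8$. Hence
$$\beta_T\ge(1-\omega/8)P-T/m .$$

Let the $T^{\ell+1}$ members first declare $\varepsilon aW_{[N]}$. The given background does not involve the labels, and it is bounded by $a/\rho_{\ell+1}\le\varepsilon a/\mu_T$. So Lemma 4.4 gives $E[W_{[N]}]\ge\beta_T$. By property 2, $W_{[N]}\le(1+\omega/8)h$. Switching the coalition to $ah$ loses at most $\varepsilon$, and the resulting profile no longer depends on the labels. In that profile,
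$$E[h]\ \ge\ \frac{(1-\omega/8)(1+\omega)}{1+\omega/8}\,p_\ell-m^{-1/8}-\frac Tm-\varepsilon\ \ge\ \Big(1+\frac{5\omega}8\Big)p_\ell-2m^{-1/8}.$$
Since $p_\ell\ge m^{-1/10}/5$, the error term is at most $\omega p_\ell/8$. Thus $E[h]\ge p_{\ell+1}$. This completes the proofs of Proposition 4.3 and Theorem 4.1. ∎

**Corollary 4.7** *Let $n=m$ and $\epsilon>0$. No truthful mechanism that makes polynomially many queries, each with an answer of polynomial length, has ratio $2^{O(\log^{1-\epsilon}m)}$. This includes mechanisms that use demand queries.*

**Remarks** Theorem 4.1 is not caused by long numbers. Only finitely many scales and backgrounds are needed, namely those that arise when the induction is unrolled from $\ell=L$, $a=1$ and the zero background. The recursion has depth $O(LT)$, and each level multiplies the scale by a rational with $O(m^{1/10}\log m)$ bits. Hence every value that we use is a rational with fewer than $m$ bits, and it suffices that the mechanism be defined on such valuations.

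A mechanism for the exact version is also a mechanism for the flexible one, so the theorem holds for both.

**Open Questions** Our bound falls short of a fixed power of $m$. One factor of $\log\log m$ in the exponent comes from the size of $\omega$. The other comes from multiplying the coalition by $T$ at every level. We do not know whether either loss is necessary.

## 5 Conclusion and Future Research

The first part of this paper shows that a coalition with a common valuation can raise that valuation at almost no loss. The second part combines this with a hybrid argument and with set disjointness. It shows that truthful mechanisms for flexible public projects cannot approach the constant ratio of the greedy algorithm without exponential communication. This remains so with randomization, arbitrary payments and arbitrary queries.

The optimal ratio lies between $m^{\Omega(1/(\log\log m)^2)}$ and $O(\sqrt m)$. Determining it is left to future research, as is the case of a constant number of agents.

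## Appendix A. Proof of Lemma 4.2

**The sets.** Partition $B$ into groups of $q$ items. Form each $A_j$ independently, by choosing one uniformly random item from each group.

Say that $j$ is *close* to $S\subseteq B$ if $|S\cap A_j|\ge(|S|+s)/9$. For $|S|=v$, this has probability at most $2^vq^{-(v+s)/9}$. There are at most $m^v$ such sets $S$, and at most $2^{sK}$ choices of $K$ labels. So the probability that some set of size $v$ has $K$ close labels is at most
$$m^v\big(2^{v+s}q^{-(v+s)/9}\big)^K=m^v2^{-9K(v+s)}\le m^{-8(v+s)}.$$
The sum over $v$ is less than $1$. Fix sets $A_j$ for which every $S$ has fewer than $K$ close labels.

**The functions.** For $\xi\in[0,1]^B$, define
$$u=s+\sum_{i\in B}\xi_i,\qquad z_j=\frac1u\sum_{i\in A_j}\xi_i,\qquad r_j=\max\{z_j-\tfrac14,0\}.$$
Suppose that $\xi$ has at most two fractional coordinates, and let $S$ be the set of coordinates equal to $1$. If $z_j\ge1/8$, then $|S\cap A_j|\ge(|S|+s)/8-2$, so $j$ is close to $S$. Hence fewer than $K$ labels have $z_j\ge1/8$. We consider only such points $\xi$.

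Fix a nondecreasing, twice continuously differentiable function $\sigma$ that equals $0$ on $(-\infty,1/8]$ and $1$ on $[1/4,\infty)$. Let $d=\lceil\log_2K\rceil+2$ and $\nu_G=(\sum_{j\in G}r_j^d)^{1/d}$. Evaluate
$$\frac{\sqrt u}{4\sqrt k}\,\sigma(z_j)\qquad\text{and}\qquad\frac{\sqrt u}{4\sqrt k}\,\sigma(\nu_G)$$
at the indicator vector of $S\cap B$, and round down to multiples of $m^{-3}$. The results are $y_j(S)$ and $g_G(S)$.

**Properties 2, 3 and 4.** Each of these functions is at most $h$, and fewer than $K$ of the $y_j$ are nonzero at any set. This gives property 2.

The function $g_G$ is monotone in $G$, and $g_\emptyset=0$. If $g_{G\cup D}(S)\ne g_G(S)$, then some $j\in D$ has $z_j>1/4$, and for this label $y_j(S)=h(S)$. This gives property 3.

For property 4, let $x=|S\cap A_j|$. If $z_j\ge1/2$, then $g_{\{j\}}(S)=h(S)\ge h_{A_j}(S)$. Otherwise $u>2x$, and so
$$\sqrt u\ge(1+\omega)\sqrt x\ge(1+\omega)\big(\sqrt{x+s}-\sqrt s\big).$$
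After division by $4\sqrt k$ and rounding, the loss is less than $m^{-1/8}$.

**Property 1.** Regard
$$\Gamma=\kappa\omega\sum_{j\in F}\sigma(z_j)+\omega'\sigma(\nu_G)$$
as a function of the variables $z_j$. The second term has nonzero derivatives only where $\nu_G\ge1/8$. There, put $c_j=r_j/\nu_G\in[0,1]$ for $j\in G$. Fewer than $K$ of the $c_j$ are nonzero, and $\sum_jc_j^d=1$. By Hölder's inequality,
$$\sum_jc_j^{d-1}\le\sum_jc_j^{d-2}\le K^{2/d}\le4 .$$
The derivatives of $\nu_G$ are
$$\frac{\partial\nu_G}{\partial z_j}=c_j^{d-1},\qquad \frac{\partial^2\nu_G}{\partial z_j\partial z_{j'}}=\frac{d-1}{\nu_G}\Big(\mathbf 1_{j=j'}\,c_j^{d-2}-c_j^{d-1}c_{j'}^{d-1}\Big).$$
It follows that the absolute values of the first partial derivatives of $\Gamma$ sum to at most some $\Lambda=O(K\kappa\omega+d\omega)=O(d\omega)$. The same bound holds for the second partial derivatives. Take $\omega=1/(c_1d)$, where $c_1\ge4$ is a fixed integer large enough that $\Lambda\le1/32$. Then $\omega=\Theta(1/\log\log m)$.

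Let $\partial_i$ denote differentiation with respect to $\xi_i$. We have $|\partial_iz_j|\le1/u$ and $|\partial_i\partial_{i'}z_j|\le2/u^2$. Therefore $|\partial_i\Gamma|\le\Lambda/u$ and $|\partial_i\partial_{i'}\Gamma|\le3\Lambda/u^2$. Since $\Gamma\ge0$, the function $f=\sqrt u\,(1+\Gamma)$ satisfies
$$\partial_if\ge\big(\tfrac12-\Lambda\big)u^{-1/2},\qquad \partial_i\partial_{i'}f\le\big(-\tfrac14+4\Lambda\big)u^{-3/2}\le-\tfrac18u^{-3/2}.$$

Integrate along the edges and two-dimensional faces of the cube, and divide by $4\sqrt k$. Before rounding, every marginal value of an item of $B$ is at least $m^{-2}$. Every second difference in two distinct items of $B$ is at most $-m^{-2}$. Rounding changes the value of each set by at most $2m^{-3}$, so these signs are preserved. Items outside $B$ have no effect.

Hence $h+\kappa\omega y_F+\omega'g_G$ is monotone and submodular. The case $\Gamma=0$ shows that $h_B$ is a type for every $B$. ∎
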